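\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\pa}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\e}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\Ha}{\mathcal H^{n-1}}
\newcommand{\LL}{\mathcal L}
\newcommand{\DD}{\mathcal D}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[The nonlocal Heintze--Karcher inequality]{Sharp Heintze--Karcher inequalities and rigidity\\ for the nonlocal mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

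\begin{abstract}
We prove the Heintze--Karcher inequality, with its sharp constant, for the nonlocal mean curvature of order $s$. It holds in $\R^n$ and on every complete manifold with nonnegative Ricci curvature. The form involving the minimum of the curvature is obtained for all $s\in(0,1)$. The integral form is obtained for $s\ge\frac{n-2}{2(n-1)}$, hence for every $s$ on surfaces and for $s\ge1/2$ in every dimension. Equality forces the manifold to be Euclidean and the domain to be a single ball. The proof rests on a sharp Li--Yau inequality for solutions of the heat equation with values in $[0,1]$.
\end{abstract}

\maketitle

\section{Introduction}

Alexandrov's characterization of spheres has two classical proofs. One is the method of moving planes \cite{A}. The other, due to Reilly \cite{Re} and Ros \cite{Ro}, goes through the Heintze--Karcher inequality \cite{HK},
\begin{equation}\label{classical}
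n\,|\Om|\le\int_{\pa\Om}\frac{n-1}{H}\,d\Ha ,
\end{equation}
for bounded domains with mean curvature $H>0$. Inequality \eqref{classical} applies to boundaries whose curvature is far from constant. It also needs no symmetry of the ambient space, only nonnegative Ricci curvature.

For the nonlocal mean curvature of Caffarelli, Roquejoffre and Savin \cite{CRS}, the method of moving planes was carried out by Ciraolo, Figalli, Maggi and Novaga \cite{CFMN} and by Cabr\'e, Fall, Sol\`a-Morales and Weth \cite{CFSW}. The purpose of this paper is to prove the nonlocal counterpart of \eqref{classical}.

Throughout, $M$ is a complete connected Riemannian manifold of dimension $n\ge2$ with $\Ric\ge0$, and $P_t=e^{t\Delta}$ is its heat semigroup. The set $\Om\subset M$ is bounded and open, with smooth nonempty boundary. It need not be connected. For $s\in(0,1)$, its nonlocal mean curvature is
\begin{equation}\label{def H}
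H_s^\Om(x)=\int_0^\infty P_t\big(\chi_{\Om^c}-\chi_\Om\big)(x)\,\frac{dt}{t^{1+s/2}}\,,\qquad x\in\pa\Om .
\end{equation}
This is the heat kernel formulation used for fractional perimeters on manifolds in \cite{CFS}. When $M=\R^n$ it is a constant multiple of the usual principal value
\[
\int_{\R^n}\frac{\chi_{\Om^c}(y)-\chi_\Om(y)}{|x-y|^{n+s}}\,dy .
\]
(Our $s$ is the $2s$ of \cite{CFMN}.) Let $h_s$ be the curvature of the Euclidean unit ball. Where $H^\Om_s>0$ we set
\[
R_s^\Om(x)=\Big(\frac{h_s}{H_s^\Om(x)}\Big)^{1/s}.
\]
This is the radius of the Euclidean ball with curvature $H_s^\Om(x)$, and it replaces $(n-1)/H$.

Our first result is the nonlocal version of \eqref{classical}.

\begin{theorem}\label{thm integral}
Let $s\in(0,1)$ satisfy $s\ge\frac{n-2}{2(n-1)}$. If $H_s^\Om>0$ on $\pa\Om$, then
\begin{equation}\label{HK}
n\,|\Om|\le\int_{\pa\Om}R_s^\Om\,d\Ha .
\end{equation}
Equality holds if and only if $M$ is isometric to $\R^n$ and $\Om$ is a ball.
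\end{theorem}

The second result bounds the volume through the minimum of the curvature. It holds for every order.

\begin{theorem}\label{thm min}
Let $s\in(0,1)$ and $R>0$. If $H_s^\Om\ge h_s\,R^{-s}$ on $\pa\Om$, then
\begin{equation}\label{HKmin}
n\,|\Om|\le R\,\Ha(\pa\Om).
\end{equation}
Equality holds if and only if $M$ is isometric to $\R^n$ and $\Om$ is a ball of radius $R$.
\end{theorem}

\begin{remark}
For a smooth domain in $\R^n$ with $H>0$ one has $R^\Om_s\to(n-1)/H$ as $s\to1^-$, see \cite{AV}. Thus \eqref{HK} gives back \eqref{classical} in the limit, whereas the stability estimate of \cite{CFMN} degenerates there.
\end{remark}

\begin{remark}
Theorem \ref{thm integral} leaves open the range $s<\frac{n-2}{2(n-1)}$, which is nonempty for $n\ge3$. The restriction is used only in Lemma \ref{lemma model}(d). Also, we do not know a nonlocal substitute for Minkowski's formula, so these inequalities do not by themselves give another proof of the nonlocal Alexandrov theorem.
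\end{remark}

The Ricci curvature reaches the nonlocal quantity \eqref{def H} through our third result. We write $\bar P_t$ for the heat semigroup of the Euclidean space $T_xM$.

\begin{theorem}\label{thm LY}
Let $f:M\to[0,1]$ be measurable, $x\in M$ and $t>0$. There is a measurable $g:T_xM\to[0,1]$ such that
\[
P_tf(x)=\bar P_tg(0),\qquad \n P_tf(x)=\n\bar P_tg(0),\qquad \Delta P_tf(x)\ge\Delta\bar P_tg(0).
\]
\end{theorem}

Thus every Euclidean lower bound for the Laplacian of such a solution, in terms of its value and its gradient, remains true on $M$. The inequality of Li and Yau \cite{LY} is one such bound. The optimal one is attained, at all points and times, by the characteristic function of any Euclidean ball.

To our knowledge Theorems \ref{thm integral} and \ref{thm min} are new even for convex sets in the plane. Integral inequalities for the nonlocal mean curvature of convex hypersurfaces, without sharp constants, were proved by Cabr\'e, Cozzi and Csat\'o \cite{CCC}. Julin and Palatucci \cite{JP} showed that the Michael--Simon inequality of \cite{CCC} can fail when convexity is weakened to $H_s^\Om\ge0$. Sharp comparisons between the classical and the fractional perimeter were obtained for $n=2$ in \cite{FI} and for $n=3$ in \cite{FLZ}.

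We now describe the method. The curvature $H_s^\Om/2$ is the constant term in the boundary expansion of the potential
\begin{equation}\label{def w}
w(x)=\int_0^\infty P_t\chi_{\Om^c}(x)\,\frac{dt}{t^{1+s/2}}\,,\qquad x\in\Om .
\end{equation}
The potentials of all Euclidean balls solve one local equation, $\Delta u=G(u,|\n u|)$. Theorem \ref{thm LY} shows that $w$ is a subsolution of it. We replace $w$ by a solution $u\ge w$, and attach to each point of $\Om$ the Euclidean ball whose potential agrees with $u$ to first order there. Near the boundary its radius is asymptotically at most $R_s^\Om$. From these balls we build a vector field with divergence at least $n$.

In $\R^n$, differential inequalities of this kind for Riesz potentials, with balls as extremals, are due to Gustafsson and Putinar \cite{GP} and to Tkachev \cite{T}. Our gradient bounds follow Weinberger \cite{W} and Modica \cite{Mo}. The final divergence identity is in the tradition of \cite{Re} and \cite{AM}.

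The equality case is more rigid than in the local setting. In \eqref{classical}, equality holds for any disjoint union of flat balls, for instance inside a flat torus. In \eqref{HK} and \eqref{HKmin} it determines both the number of components and the whole ambient manifold.

The paper is organized as follows. Section \ref{sec LY} proves Theorem \ref{thm LY}. Section \ref{sec model} collects the properties of the potential of a ball. Section \ref{sec local} constructs $u$, and Section \ref{sec HK} proves Theorems \ref{thm integral} and \ref{thm min}.

\section{A Li--Yau inequality for bounded solutions}\label{sec LY}

We use three known consequences of $\Ric\ge0$. First, $P_t1=1$, and bounded subsolutions of the heat equation obey the maximum principle. Next, for $0\le f\le1$,
\begin{equation}\label{known}
|\Delta P_tf|\le\frac n{2t}\,,\qquad \sqrt{2t}\,|\n P_tf|\le I(P_tf),
\end{equation}
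where $I$ is the Gaussian isoperimetric profile. The first bound follows from \cite{LY}, applied to $f$ and $1-f$. The second is due to Bakry and Ledoux \cite{BL}, and is an equality for Euclidean half-spaces.

Let $\gamma_t$ be the Euclidean heat kernel. A ball $B=B_r(-X)\subset\R^n$ is the set $\{q<0\}$, where
\[
q(y)=|y|^2+2X\cdot y-v\,,\qquad v=r^2-|X|^2 .
\]
Differentiating $\gamma_t$, we find for every bounded $g$
\begin{equation}\label{moments}
\int_{\R^n}g\,q\,\gamma_t\,dy=\Big(4t^2\Delta+4t\,X\cdot\n+2nt-v\Big)\bar P_tg\,(0).
\end{equation}
Among the functions $0\le g\le1$, the left-hand side is minimized by $\chi_B$ and only by $\chi_B$.

\begin{proof}[Proof of Theorem \ref{thm LY}]
{\it Step 1: the Euclidean extremal problem.} Consider the open convex set
\[
\mathcal O_t=\big\{(a,b)\in(0,1)\times\R^n:\ \sqrt{2t}\,|b|<I(a)\big\},
\]
and the map $B\mapsto(\bar P_t\chi_B(0),\n\bar P_t\chi_B(0))$ defined on balls.

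Its image contains $\mathcal O_t$. Indeed, move the center from $0$ to infinity along a ray, choosing the radius so that the first component equals $a$. The second component is parallel to the ray and starts at $0$. The balls tend to a half-space, so its length tends to $I(a)/\sqrt{2t}$.

If $B$ is mapped to $(a,b)$, then by \eqref{moments} $\chi_B$ is the unique minimizer in
\[
\Gamma(t,a,b)=\min\big\{\Delta\bar P_tg(0):\ 0\le g\le1,\ \bar P_tg(0)=a,\ \n\bar P_tg(0)=b\big\}.
\]
In particular the map is injective. Its differential with respect to $(v,X)$ is, up to nonzero factors, the Gram matrix of $1,y_1,\dots,y_n$ in $L^2(\pa B,\gamma_t)$, which is invertible. Hence $B$ and $\Gamma$ depend smoothly on $t>0$ and $(a,b)\in\mathcal O_t$. By its definition, $\Gamma$ is convex in $(a,b)$ and radial in $b$. Moreover,
\begin{equation}\label{Gamma scale}
\Gamma(t,a,b)=t^{-1}\,\Gamma(1,a,\sqrt t\,b),\qquad\Gamma(1,a,0)<0 ,
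\end{equation}
the last inequality because $b=0$ corresponds to a ball centered at the origin.

\medskip
\noindent{\it Step 2: a parabolic inequality.} Let $\vphi$ solve the heat equation on $M$, with $(\vphi,\n\vphi)\in\mathcal O_t$, and set $Q=\Delta\vphi-\Gamma(t,\vphi,\n\vphi)$. Since $(\pa_t-\Delta)\n\vphi=-\Ric(\n\vphi)$,
\begin{equation}\label{evolution Q}
(\pa_t-\Delta)Q=\mathcal N(t,\vphi,\n\vphi,\n^2\vphi)+\Ric(\n\vphi,\pa_b\Gamma),
\end{equation}
where, for a symmetric matrix $S$,
\[
\mathcal N(t,a,b,S)=-\pa_t\Gamma+\sum_{i=1}^nD^2_{(a,b)}\Gamma\,\big[(b_i,Se_i),(b_i,Se_i)\big].
\]
The Ricci term is nonnegative, because $\pa_b\Gamma$ is a nonnegative multiple of $b$. The function $\mathcal N$ is convex in $S$. We claim that, for a smooth function $c$,
\begin{equation}\label{claim N}
\mathcal N(t,a,b,S)\ge c(t,a,b)\,\big(\tr S-\Gamma(t,a,b)\big).
\end{equation}

Fix $(t,a,b)$, let $B$ be the corresponding ball, and let $S_B=\n^2\bar P_t\chi_B(0)$. Deform $B$ into sets $B_\e$, with smooth initial normal velocity $\eta$. Let $Q_\e$ be the function $Q$ of the Euclidean solution with initial datum $\chi_{B_\e}$. Near $(0,t)$ we have $Q_\e\ge0$ and $Q_0\equiv0$, by Step 1 and translation invariance. Hence $\pa_\e Q_\e\equiv0$ at $\e=0$. By \eqref{evolution Q}, $\mathcal N$ vanishes to first order in $\e$ along this family. In particular $\mathcal N(t,a,b,S_B)=0$.

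Now take $\eta$ orthogonal to the affine functions in $L^2(\pa B,\gamma_t)$. Then $a$ and $b$ do not change to first order, while $S$ changes by $(4t^2)^{-1}\int_{\pa B}\eta\;y\otimes y\,\gamma_t$. So the symmetric matrix $L=\pa_S\mathcal N(t,a,b,S_B)$ satisfies
\[
\int_{\pa B}\eta\,(Ly\cdot y)\,\gamma_t\,d\Ha=0
\]
for all such $\eta$. This means that $Ly\cdot y$ agrees with an affine function on $\pa B$, so $L=c\,{\rm Id}$. Convexity in $S$ gives \eqref{claim N}.

\medskip
\noindent{\it Step 3: the maximum principle.} For $\e\in(0,1/2)$ let $\vphi=P_{t+\e}(\e+(1-2\e)f)$. By \eqref{known}, $\n\vphi$ and $\Delta\vphi$ are bounded. Also, for $0<t_0\le t\le t_1$, the triple $(t,\vphi,\n\vphi)$ stays in a compact subset of the domain of $\Gamma$. Thus $Q$ and $c$ are bounded on $M\times[t_0,t_1]$, and $(\pa_t-\Delta)Q\ge c\,Q$. By \eqref{Gamma scale}, $Q(\cdot,t_0)>0$ if $t_0$ is small. Hence $Q\ge0$ for all $t>0$.

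This is the assertion for $\vphi$, with $g$ the characteristic function of a ball. We conclude by letting $\e\to0$ and taking a weak-$*$ limit of these functions.
\end{proof}

\section{The potential of a ball}\label{sec model}

In $\R^n$ the potential \eqref{def w} is a constant multiple of $\int_{\Om^c}|x-y|^{-n-s}dy$. For a ball $B=B_r(x_0)$ we write
\[
w_B(x)=r^{-s}\,W(\tau),\qquad X=x-x_0,\quad\rho=|X|,\quad\tau=\frac\rho r,\quad v=r^2-\rho^2 .
\]
We also set $z=\tau^2$ and $\theta=\frac{n-2}{n-1}$.

Let $F$ be Gauss's hypergeometric function. For $|x|<\ell$, the mean of $|x-y|^{-n-s}$ over $\{|y|=\ell\}$ is $\ell^{-n-s}F(1+\frac s2,\frac{n+s}2;\frac n2;|x|^2/\ell^2)$. Integrating in $\ell$ gives
\begin{equation}\label{W series}
W(\tau)=W(0)\,F\Big(\frac s2,\frac{n+s}2;\frac n2;z\Big).
\end{equation}
By the connection formula at $z=1$, we have $W=(1-\tau)^{-s}W_1+W_2$ with $W_1,W_2$ analytic near $\tau=1$. So, as $\tau\to1$,
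\begin{equation}\label{W boundary}
W=\frac{c_0}{(1-\tau)^{s}}+\frac{h_s}2+o(1),\qquad W'=\frac{s\,c_0}{(1-\tau)^{1+s}}+O\big((1-\tau)^{-s}\big).
\end{equation}
The constants $c_0>0$ and $h_s/2$ are identified in Lemma \ref{lemma expansion}, whose proof does not use this section.

Define the operator
\begin{equation}\label{def L}
\LL_{X,r}=v\,\Delta-2(2+s)\,X\cdot\n-(n+s)(2+s).
\end{equation}
A direct computation shows that
\[
\LL_{X,r}|x-y|^{-n-s}=(n+s)(2+s)\,\frac{r^2-|y-x_0|^2}{|x-y|^{n+s+2}}\,,
\]
which vanishes for $y\in\pa B$. The derivatives of $w_B$ with respect to $x_0$ and $r$ are potentials of measures on $\pa B$. Therefore
\begin{equation}\label{Jacobi}
\LL_{X,r}\,\pa_{x_0}w_B=0,\qquad\LL_{X,r}\,\pa_rw_B=0 .
\end{equation}
We describe these derivatives by the positive functions $A_0$ and $A_1$ below, and we set
\[
A_0=sW+\tau W',\qquad A_1=\frac{W'}\tau,\qquad J=A_0W''-A_0'W',\qquad\sigma=\frac{A_0A_1}{J}.
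\]
Note that
\begin{equation}\label{J}
J=sWW''-(1+s)W'^2=A_0A_1\Big(1+\tau\Big(\log\frac{A_1}{A_0}\Big)'\Big).
\end{equation}

\begin{lemma}\label{lemma model}
The following hold on $[0,1)$.
\begin{enumerate}
\item[(a)] $J>0$, $\sigma\ge1$, and $\tau A_1\le A_0\le A_1$.
\item[(b)] The functions $(1-z)A_1/W$ and $W^{1+2/s}/A_1$ are nondecreasing.
\item[(c)] There is a function $E$ with values in $(0,1)$, smooth in $z$, such that
\[
\tau E'=(n-1)(\sigma-1)E,\qquad 1-E=O\big((1-\tau)^{1-s}\big).
\]
\item[(d)] If $2s\ge\theta$, then $(1-z)\,\tau E'\le(2-\theta)(1-E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\it Step 1: a Riccati equation.} Let $\lambda=z/(1-z)$, so that $\tau\pa_\tau=2(1+\lambda)\lambda\pa_\lambda$. For $c\in\{\frac n2,\frac n2+1\}$ put $f_c(\lambda)=F(1+\frac s2,-\frac s2;c;-\lambda)$. By \eqref{W series} and Pfaff's transformation,
\[
A_0=\frac{s\,W(0)}{(1-z)^{1+s/2}}\,f_{n/2},\qquad A_1=\frac{n+s}n\,\frac{s\,W(0)}{(1-z)^{1+s/2}}\,f_{n/2+1}.
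\]
The hypergeometric equation shows that $\alpha_c=\lambda\pa_\lambda\log f_c$ solves
\[
\lambda\pa_\lambda\alpha=N_c(\lambda,\alpha):=\frac{\lambda(\frac s2-\alpha)(1+\frac s2+\alpha)-\alpha(\alpha+c-1)}{1+\lambda},
\]
with $\alpha_c=\frac{s(2+s)}{4c}\lambda+O(\lambda^2)$ near $0$. Since $N_c(\lambda,0)>0>N_c(\lambda,\frac s2)$, we have $0<\alpha_c<\frac s2$ for $\lambda>0$. In this range $\pa_\lambda N_c>0$, so $\pa_\lambda\alpha_c$ cannot have a first zero. Thus $\alpha_c$ is increasing.

Let $K=\frac{n+s}{2s}>1$ and $\underline\alpha=\frac s2\frac\lambda{\lambda+K}$. Then
\[
N_c(\lambda,\underline\alpha)-\lambda\pa_\lambda\underline\alpha\ \ge\ N_{n/2+1}(\lambda,\underline\alpha)-\lambda\pa_\lambda\underline\alpha=\frac{(1-\frac s2)\,K(K-1)\,\underline\alpha}{(1+\lambda)(\lambda+K)}>0 .
\]
Also $\underline\alpha$ has a smaller slope than $\alpha_c$ at $0$, because $(n-s)(2-s)>0$. Hence $\alpha_c\ge\underline\alpha$.

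Set $\Phi=f_{n/2}f_{n/2+1}$ and $\omega=\lambda\pa_\lambda\log\Phi$. We have shown that
\begin{equation}\label{omega}
\omega\text{ is increasing},\qquad\frac{s\lambda}{\lambda+K}\le\omega<s .
\end{equation}
In particular $\Phi$ is increasing and $\Phi=O((1-\tau)^{-s})$.

\medskip
\noindent{\it Step 2: proof of (a), (b) and (c).} By \eqref{Jacobi}, the operator
\[
f\mapsto\big(\tau^{n-1}(1-z)^{2+s}f'\big)'-(n+s)(2+s)\,\tau^{n-1}(1-z)^{1+s}f
\]
maps $A_0$ to $0$ and $W'$ to $(n-1)\tau^{n-3}(1-z)^{2+s}W'$. Therefore
\[
\big(\tau^{n-1}(1-z)^{2+s}J\big)'=(n-1)\,\tau^{n-2}(1-z)^{2+s}A_0A_1 .
\]
The function $(1-z)^{2+s}A_0A_1$ is a constant multiple of $\Phi$. Viewing $\Phi$ as a function of $\tau$ and integrating, we get $J>0$ and
\[
\sigma=\frac\Phi{\bar\Phi}\,,\qquad\text{where}\quad\bar\Phi(\tau)=\frac{n-1}{\tau^{n-1}}\int_0^\tau\xi^{n-2}\,\Phi(\xi)\,d\xi .
\]
Since $\Phi$ is increasing, $\sigma\ge1$. Since $\tau\bar\Phi'=(n-1)(\Phi-\bar\Phi)$, the function $E=\bar\Phi/\bar\Phi(1)$ satisfies (c).

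The ratio $\tau A_1/A_0=W'/A_0$ is increasing because $J>0$. The ratio $A_1/A_0$ is nonincreasing by \eqref{J} and $\sigma\ge1$. Both tend to $1$ as $\tau\to1$, by \eqref{W boundary}. This proves (a).

Write $W=\sum_jb_jz^j$, with $b_j>0$. Then
\[
(1-z)A_1=2s\sum_j\frac{j+(n+s)/4}{j+n/2}\,b_jz^j .
\]
So $(1-z)A_1/W$ is the mean of an increasing sequence with weights $b_jz^j$. Its derivative in $\log z$ is the covariance of that sequence with $j$, which is nonnegative. Finally, $J\le A_0A_1$ can be rewritten as $sWA_1'\le(2+s)W'A_1$. This proves (b).

\medskip
\noindent{\it Step 3: proof of (d).} Let $\beta=\theta/2\le s$. The functions $y=\tau\bar\Phi'$ and $\Psi=\tau\Phi'=2(1+\lambda)\,\omega\,\Phi$ satisfy
\begin{equation}\label{y eq}
\tau y'+(n-1)y=(n-1)\Psi .
\end{equation}
Set $\bar y=(n-1)\Psi/(n-1+2\beta\lambda)$. By \eqref{omega},
\begin{align*}
\frac{\tau\,(\log\bar y)'}{2\lambda}
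&\ge\frac{s(1+\lambda)}{\lambda+K}+\frac{n-1-2\beta}{n-1+2\beta\lambda}\\
&\ge s+\frac{n-1-2\beta-s(n-s)}{n+s+2s\lambda}
\ \ge\ \beta+\frac{n-1+2s^2-\beta(n+2+s)}{n+s+2s\lambda}.
\end{align*}
The last fraction is nonnegative, since $\beta s\le s^2$ and $\beta(n+2)\le n-1$. Thus $\tau\bar y'\ge2\beta\lambda\bar y$, that is, $\bar y$ is a supersolution of \eqref{y eq}. It follows that $\tau^{n-1}(\bar y-y)$ is nondecreasing, and so $y\le\bar y$.

By \eqref{y eq}, this gives $\tau y'\ge2\beta\lambda y$. Equivalently, $(1-z)^\beta\,\tau E'$ is nondecreasing. Since $dE=\tau E'\,dz/(2z)$ and $z\le1$,
\[
1-E\ge\frac{(1-z)^\beta\,\tau E'}2\int_z^1\frac{d\xi}{(1-\xi)^\beta}=\frac{(1-z)\,\tau E'}{2-\theta}.\qedhere
\]
\end{proof}

We can now write down the equation solved by all the functions $w_B$. Put
\[
a=w_B=r^{-s}W(\tau),\qquad p=|\n w_B|=r^{-1-s}W'(\tau),\qquad p_*(a)=s\,c_0^{-1/s}a^{1+1/s}.
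\]
By $J>0$ and \eqref{W boundary}, $p/p_*(a)$ is a function of $\tau$ which increases from $0$ to $1$, with positive derivative. Hence
\begin{equation}\label{diffeo}
(X,r)\mapsto(w_B,\n w_B)=\big(r^{-s}W,\ r^{-2-s}A_1X\big)
\end{equation}
is a diffeomorphism from $\{|X|<r\}$ onto $\{(a,b):a>0,\ |b|<p_*(a)\}$. We regard $\rho$, $r$ and $\tau$ as functions of $(a,p)$, and we write $\DD=p\,\pa_p$ for the derivative at fixed $a$. When $a$ is fixed, $dr=(W'/A_0)\,d\rho$ and $dp/p=d\rho/(\sigma\rho)$. With Lemma \ref{lemma model}(a), this gives for $p>0$
\begin{equation}\label{D}
\DD\rho=\sigma\rho,\qquad\DD r>0,\qquad 0<\DD\tau=\sigma\tau\Big(1-z\frac{A_1}{A_0}\Big)\le\sigma\tau(1-z).
\end{equation}

Define $G(a,p)=\Delta w_B>0$ for $0\le p<p_*(a)$. By scaling and by \eqref{Jacobi},
\begin{equation}\label{G}
G(\mu^sa,\mu^{1+s}p)=\mu^{2+s}G(a,p),\qquad G_a=\frac{(n+s)(2+s)}v,\qquad G_p=\frac{2(2+s)\rho}v .
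\end{equation}
Lemma \ref{lemma model}(a) gives $\DD\log G_p=\sigma\,(1+z-2zA_1/A_0)/(1-z)\ge0$. Lemma \ref{lemma model}(b) shows that $G_p/p=2(2+s)W/\big(a(1-z)A_1\big)$ is nonincreasing in $p$. Thus
\begin{equation}\label{G concave}
0\le p\,G_{pp}\le G_p,\qquad\text{and $G$ is a concave function of $p^2$ for $p<p_*(a)$.}
\end{equation}
If $a=c_0d^{-s}$ is fixed and $p\to p_*(a)$, then $r\to\infty$ and $r-\rho\to d$. Using \eqref{G} and Euler's relation $(2+s)G=saG_a+(1+s)pG_p$, we obtain the limits
\begin{equation}\label{G flat}
G_a=0,\qquad G_p=\frac{2+s}d,\qquad G=\frac{s(1+s)c_0}{d^{2+s}}\qquad\text{at }p=p_*(a).
\end{equation}

We extend $G(a,\cdot)$ to $p\ge p_*(a)$ by its tangent line. Then $G(a,|b|)$ is locally $C^{1,1}$ on $(0,\infty)\times\R^n$ and grows linearly in $b$. It keeps its homogeneity, and by Euler's relation it is nondecreasing in $a$.

\section{Reduction to a local equation}\label{sec local}

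We return to $\Om\subset M$. For $x\in\Om$ let $d(x)=\dist(x,\pa\Om)$. When $d(x)$ is small, $\bar x$ denotes the nearest point of $\pa\Om$. All asymptotic statements as $d\to0$ are uniform.

\begin{lemma}\label{lemma expansion}
The function $H_s^\Om$ is finite and continuous. There is $c_0=c_0(s)>0$ such that
\[
w(x)=c_0\,d(x)^{-s}+\tfrac12H_s^\Om(\bar x)+o(1)\qquad\text{as }d(x)\to0 .
\]
\end{lemma}

\begin{proof}
Let $\tilde d$ be a smooth function on $M$ which equals the signed distance near $\pa\Om$. Take it positive in $\Om$, negative outside $\overline\Om$, and constant outside a compact set. Let
\[
\vphi_0(x,t)=(4\pi t)^{-1/2}\int_{\tilde d(x)}^\infty e^{-\xi^2/4t}\,d\xi .
\]
Then $\vphi_0$ has initial datum $\chi_{\Om^c}$, and $|(\pa_t-\Delta)\vphi_0|\le Ct^{-1/2}$ for $t\le1$. Duhamel's formula gives $|P_t\chi_{\Om^c}-\vphi_0|\le C\min\{\sqrt t,1\}$. Now $\vphi_0=\frac12$ on $\pa\Om$, and $\int_0^\infty\vphi_0\,t^{-1-s/2}dt=c_0\tilde d^{-s}$ in $\Om$. The lemma follows by dominated convergence.
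\end{proof}

\begin{proposition}\label{prop sub}
Let $x\in\Om$, $X\in T_xM$, $r>|X|$, and $B=B_r(-X)\subset T_xM$. Then
\begin{equation}\label{linear sub}
\LL_{X,r}\,w(x)\ge\LL_{X,r}\,w_B(0).
\end{equation}
If equality holds, then $P_t\chi_{\Om^c}(x)=\bar P_t\chi_{B^c}(0)$ for all $t>0$. Moreover,
\begin{equation}\label{nonlinear sub}
\Delta w\ge G(w,|\n w|)\qquad\text{in }\Om .
\end{equation}
\end{proposition}

\begin{proof}
Let $\vphi=P_t\chi_{\Om^c}=1-P_t\chi_\Om$, and let $g$ be given by Theorem \ref{thm LY} for $f=\chi_\Om$. By \eqref{moments}, at the point $(x,t)$,
\[
4t^2\pa_t\vphi+4t\,X\cdot\n\vphi+(2nt-v)\vphi\le\int(1-g)\,q\,\gamma_t\le\int_{B^c}q\,\gamma_t .
\]
The last inequality is strict unless $g=\chi_B$. The right-hand side is the value of the left-hand side for $\bar P_t\chi_{B^c}$ at the origin.

Multiply by $t^{-2-s/2}$ and integrate in $t$. Inside $\Om$, the function $\vphi$ and its derivatives vanish to infinite order at $t=0$. So integration by parts gives
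\[
\int_0^\infty\pa_t\vphi\;t^{-s/2}\,dt=\frac s2\,w,\qquad\int_0^\infty\vphi\;t^{-2-s/2}\,dt=\frac2{2+s}\,\Delta w .
\]
The left-hand side therefore integrates to $-\frac2{2+s}\LL_{X,r}w(x)$. This proves \eqref{linear sub} and its equality case.

By \eqref{G}, inequality \eqref{linear sub} says that
\[
\Delta w\ge G(a,p)+G_a(a,p)\,(w-a)+G_p(a,p)\,(e\cdot\n w-p)
\]
for every unit vector $e$ and all $0\le p<p_*(a)$. Take $a=w(x)$, and $e$ in the direction of $\n w(x)$. If $|\n w(x)|<p_*(a)$, take $p=|\n w(x)|$. Otherwise let $p\to p_*(a)$. In both cases we get \eqref{nonlinear sub}.
\end{proof}

From now on we assume that $H_s^\Om>0$ on $\pa\Om$.

\begin{proposition}\label{prop u}
There is $u\in C^3(\Om)$ such that
\begin{equation}\label{PDE}
\Delta u=G(u,|\n u|),\qquad u\ge w,\qquad|\n u|<p_*(u)\qquad\text{in }\Om .
\end{equation}
Near $\pa\Om$ the function $\psi=u-c_0d^{-s}$ is bounded, and
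\begin{equation}\label{psi}
d\,|\n\psi|+d^2\,|\n^2\psi|\to0\qquad\text{as }d\to0 .
\end{equation}
\end{proposition}

\begin{proof}
{\it Step 1: existence.} For small $\delta$ let $\Om_\delta=\{d>\delta\}$. In $\Om_\delta$, the function $w$ is a subsolution and the constant $\max_{\overline{\Om_\delta}}w$ is a supersolution. Since $G$ grows linearly in the gradient, the method of sub- and supersolutions gives a solution $u_\delta\ge w$ with $u_\delta=w$ on $\pa\Om_\delta$. The comparison principle holds because $G_a\ge0$. Hence $u_\delta$ increases as $\delta$ decreases.

On a small geodesic ball $B_\e(x_0)$, the function $\e^{-s}W(\dist(\cdot,x_0)/\e)$ is a supersolution, by Laplacian comparison and $W'\ge0$. It is infinite on $\pa B_\e(x_0)$, so it lies above $u_\delta$ whenever $B_\e(x_0)\subset\Om_\delta$. By interior elliptic estimates, $u_\delta$ converges to a solution $u\ge w$ of class $C^{3,\alpha}_{\rm loc}$.

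Using interior tangent balls of a fixed radius and \eqref{W boundary}, we get $\psi\le C$ near $\pa\Om$. Lemma \ref{lemma expansion} gives
\begin{equation}\label{psi lower}
\psi(x)\ge\tfrac12H_s^\Om(\bar x)+o(1).
\end{equation}

\medskip
\noindent{\it Step 2: proof of \eqref{psi}.} Let $d_j=d(x_j)\to0$, and multiply distances by $1/d_j$ around $\bar x_j$. The rescaled domains converge smoothly to $\{y_n>0\}\subset\R^n$.

In the rescaled metric, $d_j^su$ solves the same equation as $u$. By \eqref{G flat}, $c_0(d/d_j)^{-s}$ solves it up to an error which is $O(d_j)$ in $C^1_{\rm loc}$. Their difference is $d_j^s\psi$, so both converge to $c_0y_n^{-s}$ in $C^2_{\rm loc}$. Subtracting the two equations, we obtain a linear equation for $\psi$. Its coefficients are locally uniformly Lipschitz, and its right-hand side is $O(d_j^{1-s})$. By Schauder estimates and \eqref{G flat}, a subsequence converges in $C^2_{\rm loc}$ to a bounded solution of
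\[
\Delta\psi_\infty+\frac{2+s}{y_n}\,\pa_n\psi_\infty=0\qquad\text{in }\{y_n>0\}.
\]

It suffices to show that $\psi_\infty$ is constant. For $i<n$, the derivative $\pa_i\psi_\infty$ solves the same equation and is bounded by $C/y_n$. The function $y_n^{-1-s}$ is also a solution. The maximum principle for bounded solutions in the strip $\{\delta<y_n<1/\delta\}$ gives
\[
|\pa_i\psi_\infty|\le C\delta+C\delta^sy_n^{-1-s}.
\]
Letting $\delta\to0$, we see that $\psi_\infty$ depends only on $y_n$. It is a bounded linear combination of $1$ and $y_n^{-1-s}$, hence constant.

\medskip
\noindent{\it Step 3: the gradient bound.} Let $U=(u/c_0)^{-1/s}$. By \eqref{psi},
\begin{equation}\label{ratio}
|\n U|=\frac{|\n u|}{p_*(u)}=1-\frac{1+s}s\cdot\frac{\psi+o(1)}u\qquad\text{as }d\to0 .
\end{equation}
By \eqref{psi lower} and $H_s^\Om>0$, this is less than $1$ near $\pa\Om$. By the homogeneity of $G$, we have $U\Delta U=N(|\n U|)$ with $N\in C^{1,1}_{\rm loc}$. By \eqref{G flat},
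\[
N(\xi)=(\xi-1)\big((1+s)\xi-1\big)\qquad\text{for }\xi\ge1 .
\]

The solutions $\Xi\ge1$ of the ordinary differential equation $U\,\Xi\,\Xi'=N(\Xi)$ exist for all $U>0$. Their graphs foliate $(0,\infty)\times[1,\infty)$. Suppose the compact set $\{|\n U|\ge1\}$ is nonempty. Then one of these solutions satisfies $|\n U|\le\Xi(U)$ in $\Om$, with equality somewhere.

Set $\ell=\int_1^Ud\xi/\Xi(\xi)$ and $Q=|\n\ell|^2-1\le0$. Then
\[
\Delta\ell=\frac{N(\Xi\,|\n\ell|)-N(\Xi)\,|\n\ell|^2}{U\,\Xi}.
\]
The right-hand side is a $C^{1,1}$ function of $(U,|\n\ell|)$ which vanishes when $|\n\ell|=1$. Hence, near the zero set of $Q$, Bochner's formula gives
\[
\Delta Q\ge2\,\n\ell\cdot\n\Delta\ell\ge-C\,(|Q|+|\n Q|).
\]
By the strong maximum principle, $Q$ vanishes on a component of $\Om$. This contradicts $|\n U|<1$ near $\pa\Om$.
\end{proof}

Apply the inverse of \eqref{diffeo} to $(u,\n u)$. We obtain a vector field $X$ and a function $r>|X|$ on $\Om$, both of class $C^2$. At each $x\in\Om$, the potential of the ball $B_r(-X)\subset T_xM$ has at the origin the same value, gradient and Laplacian as $u$ has at $x$. Accordingly $\rho=|X|$, $\tau$ and $v$ are now functions on $\Om$.

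\begin{proposition}\label{prop radius}
Near $\pa\Om$, the function $r$ lies between two positive constants, and $r(1-\tau)/d\to1$. Unless $M=\R^n$ and $\Om$ is a ball, there is $\e_0>0$ such that
\begin{equation}\label{strict}
r(x)\le R_s^\Om(\bar x)-\e_0\qquad\text{near }\pa\Om .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{ratio}, $\tau\to1$ as $d\to0$. By \eqref{W boundary},
\[
\frac{|\n u|}{p_*(u)}=1-\frac{1+s}s\cdot\frac{h_s/2+o(1)}{W(\tau)} .
\]
Comparing with \eqref{ratio}, and using $u=r^{-s}W(\tau)$ and Lemma \ref{lemma expansion}, we find
\begin{equation}\label{r boundary}
h_s\,r^{-s}=2\psi+o(1)=H_s^\Om(\bar x)+2(u-w)+o(1).
\end{equation}
So $r$ lies between two positive constants. Since $r^{-s}W(\tau)\sim c_0d^{-s}$, we also get $r(1-\tau)/d\to1$.

Let $\LL$ be the operator \eqref{def L} with the variable coefficients $X(x)$ and $v(x)$. By \eqref{linear sub}, the function $\zeta=u-w\ge0$ satisfies $\LL\zeta\le0$.

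\medskip
\noindent{\it Case 1: $\zeta>0$ in $\Om$.} As $d\to0$ we have $v=(2r+o(1))\,d$ and $X\cdot\n d=-r+o(1)$. For a large constant $K$, it follows that in a collar $\{d\le\delta\}$
\begin{align*}
\LL(1+Kd)&=(2+s)(2Kr-n-s)+o(1)>0,\\
\LL(d^{-1})&=(-2sr+o(1))\,d^{-2}<0 .
\end{align*}
Choose $\e>0$ with $\zeta\ge\e(1+Kd)$ on $\{d=\delta\}$. The maximum principle gives $\zeta+\e'/d\ge\e(1+Kd)$ in the collar, for every $\e'>0$. Thus $\zeta\ge\e$ there, and \eqref{strict} follows from \eqref{r boundary}.

\medskip
\noindent{\it Case 2: $\zeta$ vanishes somewhere.} By the strong maximum principle, $u=w$ on a component of $\Om$. Let $x_0$ be a minimum point of $u$ in that component, so that $X(x_0)=0$. Put $r_0=r(x_0)$, and let $\bar\vphi(|y|,t)$ be the Euclidean solution of the heat equation with initial datum $\chi_{\{|y|\ge r_0\}}$. Equality holds in \eqref{linear sub} at $x_0$, so
\begin{equation}\label{equal heat}
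P_t\chi_{\Om^c}(x_0)=\bar\vphi(0,t)\qquad\text{for all }t>0 .
\end{equation}

The Gaussian bounds of \cite{LY} give $-4t\log P_t\chi_{\Om^c}(x_0)\to d(x_0)^2$ as $t\to0$. Hence $d(x_0)=r_0$, and $B_{r_0}(x_0)\subset\Om$.

Let $\varrho=\dist(\cdot,x_0)$. For $t>0$, the radial derivative of $\bar\vphi$ is positive away from the origin. Also $\Delta\varrho\le(n-1)/\varrho$ in the sense of distributions. So $\bar\vphi(\varrho,t)-P_t\chi_{\Om^c}$ is a bounded weak supersolution of the heat equation with nonnegative initial datum. By \eqref{equal heat} and the strong maximum principle, it vanishes identically.

It follows that $\Om=B_{r_0}(x_0)$ up to a null set, and that $\Delta\varrho=(n-1)/\varrho$ in the sense of distributions. Thus all balls centered at $x_0$ have Euclidean volume. By the equality case of Bishop's inequality, $M=\R^n$. Since $\Om$ has smooth boundary, it is a ball.
\end{proof}

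\section{The Heintze--Karcher inequalities}\label{sec HK}

Euclidean balls give equality in \eqref{HK}. A Euclidean ball satisfying the assumption of Theorem \ref{thm min} has radius at most $R$. So it satisfies \eqref{HKmin}, with equality exactly when its radius is $R$. By Proposition \ref{prop radius}, it remains to prove the strict inequalities when \eqref{strict} holds.

\begin{proof}[Proof of Theorem \ref{thm integral}]
{\it Step 1: a divergence identity.} Let $E$ be as in Lemma \ref{lemma model}, and set
\[
j(\tau)=\frac{1-E(\tau)}{n-1}>0,\qquad Y=X+j(\tau)\Big((n-1-\Div X)\,X+\n_XX\Big).
\]
Since $j$ is smooth in $\tau^2$, the field $Y$ is of class $C^1$ in $\Om$.

We compute $\Div Y$ where $p=|\n u|>0$. Let $\nu=\n u/p$, so that $X=\rho\nu$. Let $H=\Div\nu$ be the mean curvature of the level sets of $u$, and let $\mathring{\rm II}$ be their traceless second fundamental form. Put
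\[
h=H-\frac{n-1}\rho,\qquad Z=h\,\nu-\n_\nu\nu,\qquad k=\rho^2j(\tau).
\]
Then $Y=\rho\nu-kZ$.

For a function $f$ of $(u,p)$, or equivalently of $(\rho,r)$, let $\dot f$ be its derivative in $\rho$ at fixed $r$. In this notation $\dot u=p$, and the equation in \eqref{PDE} reads
\[
\pa_\nu p+pH=\dot p+\frac{n-1}\rho\,p .
\]
Thus $\pa_\nu p=\dot p-ph$. The tangential gradient of $p$ is $p\,\n_\nu\nu$. Therefore
\begin{equation}\label{chain}
\n f=\dot f\,\nu-(\DD f)\,Z .
\end{equation}
By \eqref{D}, $\pa_\nu\rho=1-\sigma\rho h$, and so
\[
\Div(\rho\nu)=n-(\sigma-1)\rho h .
\]
Next, $\Div(H\nu-\n_\nu\nu)=\theta H^2-|\mathring{\rm II}|^2-\Ric(\nu,\nu)$. Subtracting $\Div\big((n-1)\nu/\rho\big)$ gives
\[
\Div Z=\theta h^2+\big(n-3-(n-1)\sigma\big)\frac h\rho-|\mathring{\rm II}|^2-\Ric(\nu,\nu).
\]
Finally, \eqref{chain} gives $\n k\cdot Z=\rho\,(2j+\tau j')\,h-(\DD k)\,|Z|^2$.

The terms of $\Div Y$ which are linear in $h$ add up to
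\[
-\rho h\,\Big(\tau j'+(\sigma-1)\big(1-(n-1)j\big)\Big).
\]
This vanishes by Lemma \ref{lemma model}(c). We arrive at
\begin{equation}\label{identity}
\Div Y=n+(\DD k-\theta k)\,h^2+(\DD k)\,|\n_\nu\nu|^2+k\,\Big(|\mathring{\rm II}|^2+\Ric(\nu,\nu)\Big).
\end{equation}
By \eqref{D}, Lemma \ref{lemma model}(d) and $\sigma\ge1$,
\[
\DD k\ge\frac{\sigma\rho^2}{n-1}\Big(2(1-E)-(1-z)\,\tau E'\Big)\ge\sigma\theta k\ge\theta k\ge0 .
\]
Hence $\Div Y\ge n$ on $\{\n u\ne0\}$. This set is dense because $\Delta u>0$, so $\Div Y\ge n$ in all of $\Om$.

\medskip
\noindent{\it Step 2: the boundary flux.} Near $\pa\Om$, the vector $\nu$ is the normalization of $-\n d+d^{1+s}\n\psi/(sc_0)$. By \eqref{psi}, $|\n\nu|=o(d^{s-1})$. Since $\rho$ is bounded below there, $|Z|=o(d^{s-1})$. On the other hand, $k=O(d^{1-s})$ by Lemma \ref{lemma model}(c) and Proposition \ref{prop radius}. With \eqref{strict}, we obtain
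\[
|Y(x)|\le r(x)+o(1)\le R_s^\Om(\bar x)-\e_0+o(1).
\]
Apply the divergence theorem in $\Om_\delta$ and let $\delta\to0$. This gives
\[
n\,|\Om|\le\int_{\pa\Om}\big(R_s^\Om-\e_0\big)\,d\Ha .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm min}]
Let $r_0=\sup_\Om r$, which is finite by Proposition \ref{prop radius}. We show that $r_0<R$ and that $n|\Om|\le r_0\,\Ha(\pa\Om)$. After rescaling the metric we may assume $r_0=1$.

Then $u=r^{-s}W(\tau)\ge W(0)$, so we can define $\varrho=W^{-1}(u)\in[0,1)$ and $\vphi=\varrho^2/2$. The function $W$ is smooth in $z$ with positive derivative, so $\vphi=f(u)$ for a smooth $f$ with $f'(u)=1/A_1(\varrho)$. Since $r\le1$ and $\DD r>0$, we have $p=|\n u|\le W'(\varrho)$. Equivalently,
\begin{equation}\label{P function}
Q:=|\n\vphi|^2-2\vphi\le0,\qquad\text{with equality exactly where }r=1 .
\end{equation}
Moreover,
\begin{equation}\label{lap phi}
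\Delta\vphi=f'(u)\,G(u,p)+f''(u)\,p^2 .
\end{equation}
The right-hand side equals $n$ when $p=W'(\varrho)$, because $\vphi=|x|^2/2$ for the Euclidean unit ball.

\medskip
\noindent{\it Step 1: the bound on $r_0$.} By the last observation, $\Delta\vphi=n+bQ$ for some $b\in C^1(\Om)$. Bochner's formula and $\Ric\ge0$ give, locally in $\Om$,
\[
\Delta Q\ge\frac2n(\Delta\vphi)^2-2\Delta\vphi+2\,\n\vphi\cdot\n(bQ)\ge-C\,(|Q|+|\n Q|).
\]
So if $r$ attains its supremum, it is constant on a component of $\Om$. In every case $r_0=\limsup_{d\to0}r$. Since $R_s^\Om\le R$, \eqref{strict} gives $r_0<R$.

\medskip
\noindent{\it Step 2: the bound on the volume.} By \eqref{G concave}, the right-hand side of \eqref{lap phi} is a concave function of $p^2$ on $[0,W'(\varrho)^2]$. It equals $n$ at the right endpoint.

The value $p=0$ corresponds to the center of a ball of radius $(W(0)/u)^{1/s}$. There the right-hand side equals
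\[
n\,\frac{A_1(0)}{A_1(\varrho)}\Big(\frac{W(\varrho)}{W(0)}\Big)^{1+2/s},
\]
which is at least $n$ by Lemma \ref{lemma model}(b). Hence $\Delta\vphi\ge n$ in $\Om$, while $|\n\vphi|\le\varrho<1$ by \eqref{P function}. Integrating over $\Om_\delta$ and letting $\delta\to0$ gives $n|\Om|\le\Ha(\pa\Om)$, as required.
\end{proof}

\begin{thebibliography}{CFMN}

\bibitem[AV]{AV} N. Abatangelo, E. Valdinoci, A notion of nonlocal curvature, \emph{Numer. Funct. Anal. Optim.} 35 (2014).

\bibitem[AM]{AM} V. Agostiniani, L. Mazzieri, Monotonicity formulas in potential theory, \emph{Calc. Var. Partial Differential Equations} 59 (2020).

\bibitem[A]{A} A. D. Alexandrov, A characteristic property of spheres, \emph{Ann. Mat. Pura Appl.} 58 (1962).

\bibitem[BL]{BL} D. Bakry, M. Ledoux, L\'evy--Gromov's isoperimetric inequality for an infinite dimensional diffusion generator, \emph{Invent. Math.} 123 (1996).

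\bibitem[CCC]{CCC} X. Cabr\'e, M. Cozzi, G. Csat\'o, A fractional Michael--Simon Sobolev inequality on convex hypersurfaces, arXiv:2004.13129.

\bibitem[CFSW]{CFSW} X. Cabr\'e, M. M. Fall, J. Sol\`a-Morales, T. Weth, Curves and surfaces with constant nonlocal mean curvature: meeting Alexandrov and Delaunay, \emph{J. Reine Angew. Math.} 745 (2018).

\bibitem[CRS]{CRS} L. Caffarelli, J.-M. Roquejoffre, O. Savin, Nonlocal minimal surfaces, \emph{Comm. Pure Appl. Math.} 63 (2010).

\bibitem[CFS]{CFS} M. Caselli, E. Florit-Simon, J. Serra, Fractional Sobolev spaces on Riemannian manifolds, \emph{Math. Ann.} 390 (2024).

\bibitem[CFMN]{CFMN} G. Ciraolo, A. Figalli, F. Maggi, M. Novaga, Rigidity and sharp stability estimates for hypersurfaces with constant and almost-constant nonlocal mean curvature, \emph{J. Reine Angew. Math.} 741 (2018).

\bibitem[FLZ]{FLZ} S. Fan, G.-D. Li, J. Zhang, Balls maximize fractional perimeter at fixed perimeter in $\R^3$, arXiv:2612.14454.

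\bibitem[FI]{FI} R. L. Frank, P. Ivanisvili, Sharp comparison between the perimeter and its fractional analogue in two dimensions, arXiv:2609.14513.

\bibitem[GP]{GP} B. Gustafsson, M. Putinar, The exponential transform: a renormalized Riesz potential at critical exponent, \emph{Indiana Univ. Math. J.} 52 (2003).

\bibitem[HK]{HK} E. Heintze, H. Karcher, A general comparison theorem with applications to volume estimates for submanifolds, \emph{Ann. Sci. \'Ecole Norm. Sup.} 11 (1978).

\bibitem[JP]{JP} V. Julin, G. Palatucci, A counterexample to the fractional Michael--Simon inequality, arXiv:2610.27973.

\bibitem[LY]{LY} P. Li, S.-T. Yau, On the parabolic kernel of the Schr\"odinger operator, \emph{Acta Math.} 156 (1986).

\bibitem[Mo]{Mo} L. Modica, A gradient bound and a Liouville theorem for nonlinear Poisson equations, \emph{Comm. Pure Appl. Math.} 38 (1985).

\bibitem[Re]{Re} R. C. Reilly, Applications of the Hessian operator in a Riemannian manifold, \emph{Indiana Univ. Math. J.} 26 (1977).

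\bibitem[Ro]{Ro} A. Ros, Compact hypersurfaces with constant higher order mean curvatures, \emph{Rev. Mat. Iberoamericana} 3 (1987).

\bibitem[T]{T} V. G. Tkachev, Sharp pointwise gradient estimates for Riesz potentials with a bounded density, \emph{Anal. Math. Phys.} 8 (2018).

\bibitem[W]{W} H. F. Weinberger, Remark on the preceding paper of Serrin, \emph{Arch. Rational Mech. Anal.} 43 (1971).

\end{thebibliography}

\end{document}
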